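\documentclass[12pt]{amsart}
\usepackage{enumitem,amssymb,geometry,mathtools}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\kb}{\overline{k}}
\newcommand{\tw}[2]{{}^{#2}\!{#1}}

\newtheorem{thm}{Theorem}
\newtheorem*{que*}{Question}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
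\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\begin{document}

\begin{abstract}
Let \(G\) be a finite group of exponent \(e\) acting faithfully on a smooth, projective, geometrically connected variety \(X\) of dimension \(n\), over a field in which \(|G|\) is invertible.
We prove that \(|G|\) divides \(e^n\) times each Chern number of \(X\).
The same holds for almost complex manifolds.
It follows that the largest order of a finite subgroup of exponent \(p^a>1\) in the Cremona group \(\operatorname{Cr}_n(\mathbb{C})\) is exactly \(p^{an+\lfloor n/(p-1)\rfloor}\), for every \(n\) and every prime \(p\).

We also study the Minkowski bound for \(p\)-subgroups of \(\operatorname{Cr}_n(k)\), where \(k\) is a field of characteristic zero containing exactly \(p^m>2\) roots of unity of \(p\)-power order.
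For each \(n\), we compute this bound for all but finitely many pairs \((p,m)\).
\end{abstract}

\title{Exponents and Chern numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let \(G\) be a finite group acting faithfully on a smooth, projective, geometrically connected variety \(X\) of dimension \(n>0\), over a field \(k\) in which \(|G|\) is invertible.
Let \(e\) be the exponent of \(G\).

In two classical situations, the order of \(G\) is controlled by \(e\).
If \(X\) is a curve, the Riemann--Hurwitz formula shows that \(|G|\) divides \(e\cdot\deg c_1(T_X)\) (see \cite{Kul}).
If \(G\) fixes a point, it is a linear group of degree \(n\), and then \(|G|\) divides \(e^n\) by a theorem of Herzog and Praeger \cite{HP}.
Our main result needs no assumption on the dimension or on the fixed points.

\begin{thm}[see (\ref{th:main})]
\label{intro:main}
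The order of \(G\) divides \(e^n d\), for every Chern number \(d\) of \(X\).
\end{thm}

One may also take for \(d\) the \(G\)-index of \(X\), as defined in \cite[\S1]{Hau}; in this form the statement contains the theorem of Herzog and Praeger.

When \(d\) is the Euler number, Theorem~\ref{intro:main} follows from the linear case by counting orbits.
That argument does not extend to the other Chern numbers, since a \(p\)-group can act without fixed points on a variety having a Chern number prime to \(p\) \cite[\S10]{Hau}.
Nor does the theorem reduce to abelian subgroups: for \(p\) odd, there are groups of exponent \(p\) and order \(p^N\) whose abelian subgroups all have rank \(O(\sqrt N)\) \cite{Ols}.

The closest earlier result is due to Haution \cite[Theorem~4]{Hau}: if \(G\) is a \(p\)-group and some Chern number of \(X\) has \(p\)-adic valuation at most \(c\), then \(G\) embeds in \(\GL_{p^cn}(k(\zeta_p))\).
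This gives \(|G|\le e^{p^cn}\), whereas Theorem~\ref{intro:main} gives \(|G|\le p^ce^n\).
The two bounds agree for \(c=0\).
For rationally connected varieties, however, the value of \(c\) provided by the Todd genus is \(\lfloor n/(p-1)\rfloor\).
The first bound is then doubly exponential in \(n\), while the second one turns out to be optimal.
We thus solve the restricted Burnside problem for prime-power exponents in the Cremona group \(\Cr_n(\Cc)\) of birational automorphisms of \(\Pp^n\), in its exact form:

\begin{thm}[see (\ref{th:Burnside})]
\label{intro:Burnside}
Let \(p\) be a prime and \(a,n\ge1\).
The largest order of a finite subgroup of \(\Cr_n(\Cc)\) of exponent dividing \(p^a\) is
\[
p^{an+\lfloor n/(p-1)\rfloor}.
\]
No larger finite group of such exponent acts faithfully on a rationally connected complex variety of dimension \(n\).
\end{thm}

For elementary abelian groups, the upper bound is the rank inequality of Koll\'ar and Zhuang \cite[Corollary~9]{KZ}.
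For \(p>n+1\) it is due to Xu \cite{Xu}, who showed that all \(p\)-subgroups are then abelian of rank at most \(n\).\\

Next we let the arithmetic of the base field bound the exponent.
Minkowski showed that the largest order of a finite \(p\)-subgroup of \(\GL_n(\Zz)\) is \(p^{M(n,p)}\), where
\[
M(n,p)=\Big\lfloor \frac{n}{p-1}\Big\rfloor+\Big\lfloor \frac{n}{p(p-1)}\Big\rfloor+\Big\lfloor \frac{n}{p^2(p-1)}\Big\rfloor+\dotsb.
\]
Serre \cite{Ser09} found the corresponding optimal bound for \(\Cr_2(k)\).
In higher rank, and for \(k\) finitely generated over \(\Qq\), a bound exists by \cite{PS} and \cite{Bir}.
Explicit bounds are given in \cite{Zai} for \(\Cr_3(\Qq)\), and in \cite[\S12]{Hau} for \(p\)-subgroups in every rank; the latter bounds \(v_p(|G|)\) by a quantity exponential in \(n\).

\begin{thm}[see (\ref{cor:all_m}) and (\ref{th:Minkowski})]
\label{intro:Minkowski}
Assume that \(k\) contains exactly \(p^m\) roots of unity of \(p\)-power order, where \(2<p^m<\infty\).
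Assume that \(G\) is a \(p\)-group and that \(\chi(X,\Oc_X)\) is prime to \(p\).
Then
\[
v_p(|G|)\le mn+(2\lceil\log_pn\rceil+1)n+\Big\lfloor\frac n{p-1}\Big\rfloor.
\]
If \(m>41n^3\) or \(p>n+1\), then
\[
v_p(|G|)\le mn+M(n,p).
\]
\end{thm}

The case \(p>n+1\) is contained in \cite{Hau}.
The value \(mn+M(n,p)\) is attained by a group of automorphisms of the variety \(\Gm^n\).
In characteristic zero it is therefore the exact Minkowski bound of \(\Cr_n(k)\) at \(p\), except possibly for finitely many pairs \((p,m)\) in each rank.
For \(n=2\) we recover Serre's values \(2m+3\), \(2m+1\) and \(2m\), for \(p=2\), \(p=3\) and \(p>3\).

Exceptional pairs do occur (see (\ref{rem:Fermat})), and we do not determine the exact bound for them.
In particular, our result at the prime \(2\) over \(\Qq\) is only optimal up to a factor of order \(\log n\), and it leaves the following open:
\begin{que*}
Is \(2^{3n+v_2(n!)}\) the largest order of a finite \(2\)-subgroup of \(\Cr_n(\Qq)\)?
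\end{que*}

The proof of Theorem~\ref{intro:main} is short, and does not involve essential dimension.
As in the work of Blichfeldt and Schur on linear groups (see \cite{Ser07}), we construct a virtual character of \(G\) which vanishes outside the identity.
A Chern number is the degree of a class in equivariant \(K\)-theory which becomes a zero-cycle when the action is forgotten.
The Adams operation \(\psi^e\) multiplies this degree by \(e^n\), and it erases the action of \(g\in G\) along the fixed locus of \(g\).
For \(g\ne1\) that locus has dimension \(<n\), so that all terms of the Lefschetz formula vanish.

For Theorem~\ref{intro:Minkowski} we need in addition to bound \(p\)-adic denominators in the Lefschetz formula.
The individual terms can have large denominators, but most of these cancel when the terms are grouped along the fixed locus of a power of \(g\).

\subsection*{Outline of the paper}
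In \S\ref{sect:K} we recall the Lefschetz formula and lift Chern numbers to equivariant \(K\)-theory.
Theorem~\ref{intro:main} is proved in \S\ref{sect:main}, along with its topological version and a consequence for essential dimension.
Theorem~\ref{intro:Burnside} is deduced in \S\ref{sect:birat}.
The \(p\)-adic estimates are established in \S\ref{sect:p-adic}.
They lead to the first bound of Theorem~\ref{intro:Minkowski} in \S\ref{sect:orders}, and to the second one in \S\ref{sect:Minkowski}.

\section{Equivariant \texorpdfstring{\(K\)}{K}-theory}
\label{sect:K}

\subsection*{Conventions}
We work over a field \(k\) with algebraic closure \(\kb\), and \(p\) is a prime invertible in \(k\).
Groups acting on varieties are finite, of order invertible in \(k\), and act by \(k\)-automorphisms.
Varieties need not be connected.

Let \(\Omega\) be an algebraic closure of \(\Qq_p\), with its valuation \(v=v_p\) normalized by \(v(p)=1\).
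We identify the group of roots of unity of \(\kb\) with a subgroup of \(\Omega^\times\).
If \(z\in\Omega^\times\) has order \(p^j>1\), then \(v(1-z)=1/\varphi(p^j)\), where \(\varphi\) is Euler's function.

\subsection*{The Lefschetz formula}
\begin{para}
\label{p:tangent}
Let \(G\) act on a smooth projective variety \(X\).
As \(|G|\) is invertible in \(k\), the action of a stabilizer can be linearized on the completed local ring.
Hence fixed loci are smooth.
Moreover, if \(X\) is geometrically connected and the action is faithful, the stabilizer of a geometric point acts faithfully on the tangent space.
\end{para}

\begin{para}
We denote by \(K_G(X)\) the Grothendieck ring of equivariant vector bundles on \(X\).
It coincides with the Grothendieck group of equivariant coherent sheaves, and satisfies homotopy invariance and localization \cite{Tho}.
For \(u\in K_G(X)\), let \(\chi(X,u)\colon G\to\Omega\) be the (Brauer) character of \(\sum(-1)^iH^i(X_{\kb},u)\).
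It is an integral combination of the irreducible characters of \(G\), and \(\chi(X,u)(1)\) is the usual Euler characteristic.
\end{para}

\begin{para}
\label{p:Lefschetz}
Let \(g\in G\), and let \(F\) be a connected component of the fixed locus \(X^g_{\kb}\), with normal bundle \(N_F\).
A \(\langle g\rangle\)-equivariant bundle \(E\) on \(F\) is the sum of the eigenbundles \(E_z\) of \(g\).
Setting \(\ch_g(E)=\sum_z z\ch(E_z)\) defines a ring morphism \(K_{\langle g\rangle}(F)\to\CH(F)\otimes\Omega\).
The Lefschetz--Riemann--Roch formula \cite{Don,BFQ} states that
\begin{equation}
\label{eq:Lefschetz}
\chi(X,u)(g)=\sum_F\Lambda_F(g,u),\qquad
\Lambda_F(g,u)=\deg\frac{\ch_g(u|_F)\,\td(T_F)}{\ch_g(\lambda_{-1}N_F^\vee)},
\end{equation}
where \(F\) runs over the connected components of \(X^g_{\kb}\).
\end{para}

\subsection*{Punctual classes}
\begin{para}
\label{p:operations}
Let \(E\) be an equivariant bundle of rank \(r\), written formally as a sum of line bundles \(x_1+\dots+x_r\).
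A symmetric polynomial in the \(x_\nu\) with integral coefficients is a polynomial in the exterior powers of \(E\), hence defines an element of \(K_G(X)\).
We denote by \(\gamma_i(E)\) the \(i\)-th elementary symmetric function of the \(x_\nu-1\), so that
\[
\ch(\gamma_i(E))=c_i(E)+\text{terms of codimension }>i.
\]
The Adams operation \(\psi^e\) is the ring endomorphism of \(K_G(X)\) such that \(\psi^e(E)=x_1^e+\dots+x_r^e\).
It commutes with pullbacks, and \(\ch_i(\psi^eu)=e^i\ch_i(u)\).
\end{para}

\begin{para}
\label{p:index}
Let \(V\ne0\) be a faithful representation of \(G\), and \(V^\circ\) the open subscheme where the action is free.
The generic fiber of \(V^\circ\to V^\circ/G\) is a \(G\)-torsor \(T_0\) over the field \(F_0=k(V^\circ/G)\).
Following \cite[\S1]{Hau}, we write \(\ind_G(X)\) for the gcd of the degrees of the closed points of the \(F_0\)-variety \(\tw X{T_0}=(X\times T_0)/G\).
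\end{para}

\begin{definition}
Assume that \(X\) has pure dimension \(n\).
A class \(u\in K_G(X)\) is \emph{punctual of degree \(d\)} if its ordinary Chern character \(\ch(u)\in\CH(X_{\kb})\otimes\Qq\) is concentrated in codimension \(n\), and has degree \(d\).
\end{definition}

\begin{lemma}
\label{lemm:punctual}
Let \(X\) be a smooth projective variety of pure dimension \(n\) with a \(G\)-action.
If \(d\) is a Chern number of \(X\), or if \(d=\ind_G(X)\), then \(K_G(X)\) contains a punctual class of degree \(d\).
\end{lemma}
\begin{proof}
The punctual classes form a subgroup, on which the degree is additive.
If \(i_1+\dots+i_r=n\), the class \(\gamma_{i_1}(T_X)\dotsm\gamma_{i_r}(T_X)\) has Chern character \(c_{i_1}(T_X)\dotsm c_{i_r}(T_X)\).
This settles the case of Chern numbers.

By homotopy invariance and localization, the composite
\[
K_G(X)\to K_G(X\times V^\circ)=K_0((X\times V^\circ)/G)\to K_0(\tw X{T_0})
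\]
is surjective.
Let \(u\) be a preimage of the class of a closed point of degree \(d\).
Choose an algebraic closure \(\overline F\supset\kb\) of \(F_0\), and an \(\overline F\)-point of \(T_0\).
This identifies \((\tw X{T_0})_{\overline F}\) with \(X_{\overline F}\), and the resulting map \(K_G(X)\to K_0(X_{\overline F})\) forgets the action and extends scalars.
So \(\ch(u)\) becomes a zero-cycle of degree \(d\) over \(\overline F\).
Since field extensions induce injections on rational Chow groups, the class \(u\) is punctual of degree \(d\).
\end{proof}

\section{The divisibility theorem}
\label{sect:main}

\begin{theorem}
\label{th:main}
Let \(X\) be a smooth projective variety of pure dimension \(n\), with a generically free \(G\)-action.
Let \(e\ge1\) be an integer such that \(g^e=1\) whenever \(X^g\ne\varnothing\).
If \(d\) is a Chern number of \(X\), or if \(d=\ind_G(X)\), then \(|G|\) divides \(e^nd\).
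\end{theorem}
\begin{proof}
By (\ref{lemm:punctual}) there is a punctual class \(u\) of degree \(d\).
Consider the virtual character \(\rho=\chi(X,\psi^eu)\).
We have \(\ch(\psi^eu)=e^n\ch(u)\), so the formula \eqref{eq:Lefschetz} for \(g=1\) gives \(\rho(1)=e^nd\).

Let now \(g\ne1\), and let \(F\) be a component of \(X^g_{\kb}\).
Then \(g^e=1\), and \(\dim F<n\) because the action is generically free.
A \(\langle g\rangle\)-equivariant bundle \(E\) on \(F\) is a sum of bundles \(\theta\otimes E_\theta\), where \(\theta\) is a character of \(\langle g\rangle\) and \(g\) acts trivially on \(E_\theta\).
As \(\theta^e=1\), we have \(\psi^e(E)=\sum_\theta\psi^e(E_\theta)\), and thus \(\ch_g(\psi^eE)=\ch(\psi^eE)\).
It follows that
\[
\ch_g\big((\psi^eu)|_F\big)=\ch(\psi^eu)|_F=e^n\ch(u)|_F.
\]
This class has codimension \(n>\dim F\), hence vanishes.
By \eqref{eq:Lefschetz} we obtain \(\rho(g)=0\).

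The multiplicity of the trivial character in \(\rho\) is therefore \(e^nd/|G|\), and this number must be an integer.
\end{proof}

A faithful action on a smooth geometrically connected variety is generically free, so Theorem~\ref{intro:main} follows.

\begin{remark}
The order of \(G\) has to be invertible in \(k\): the additive group of a finite subfield of \(k\) has prime exponent, and acts faithfully on \(\Pp^1\).
\end{remark}

The version with the \(G\)-index bounds the amount by which an extension of given degree can lower the essential dimension of a generic torsor.
\begin{corollary}
Assume that \(k\) has characteristic zero, and let \(e\) be the exponent of \(G\).
With the notation of (\ref{p:index}), let \(L/F_0\) be a field extension of degree \(d\).
Then \(|G|\) divides \(d\cdot e^{\ed((T_0)_L)}\).
\end{corollary}
\begin{proof}
The torsor \((T_0)_L\) descends to a finitely generated extension of \(k\) of transcendence degree \(n=\ed((T_0)_L)\).
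Spreading out, and using equivariant completion and resolution, we find a smooth projective variety \(X\) of pure dimension \(n\) with a generically free \(G\)-action, and an equivariant morphism \((T_0)_L\to X\).
The latter is an \(L\)-point of \(\tw X{T_0}\).
So \(\ind_G(X)\) divides \(d\), and (\ref{th:main}) applies.
\end{proof}

The proof of (\ref{th:main}) carries over to differential topology.
\begin{proposition}
Let \(G\) be a finite group of exponent \(e\) acting smoothly and faithfully on a closed connected manifold \(X\) of dimension \(2n\).
\begin{enumerate}[label=(\roman*)]
\item If \(G\) preserves an almost complex structure, then \(|G|\) divides \(e^nd\) for every Chern number \(d\) of \(X\).
\item If \(G\) preserves an orientation, then \(|G|\) divides \((2e)^nd\) for every Pontryagin number \(d\) of \(X\).
\end{enumerate}
\end{proposition}
\begin{proof}
Using the classes \(\gamma_i\) of the bundle \(T_X\), resp.\ \(T_X\otimes\Cc\), we find \(u\) in topological equivariant \(K\)-theory such that \(\ch(u)\) lies in \(H^{2n}(X,\Qq)\) and has degree \(d\).
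Let \(\rho\) be the equivariant index of the Dolbeault symbol, resp.\ the signature symbol, twisted by \(\psi^eu\).
By the index theorem, \(\rho(1)=e^nd\), resp.\ \(2^ne^nd\).
By the fixed-point formula \cite[\S3]{AS}, the value \(\rho(g)\) is the integral over \(X^g\) of a multiple of \(\ch_g((\psi^eu)|_{X^g})\).
For \(g\ne1\) we have \(\dim X^g<2n\), and this class vanishes as before.
\end{proof}

\section{Birational automorphisms}
\label{sect:birat}

\begin{para}
\label{p:Todd}
Let \(\tau_n=\prod_q q^{\lfloor n/(q-1)\rfloor}\), where \(q\) runs over the primes.
The product of the \(n\)-th Todd polynomial with \(\tau_n\) has integral coefficients \cite[\S1.7]{Hir}.
Hence, if \(X\) is smooth and projective of pure dimension \(n\), the integer \(\tau_n\chi(X,\Oc_X)\) is a Chern number of \(X\).
\end{para}

\begin{para}
\label{p:regularization}
Assume that \(k\) has characteristic zero, and let \(X\) be smooth, projective and geometrically connected of dimension \(n\).
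A finite group \(G\) of birational automorphisms of \(X\) acts faithfully on some smooth projective variety \(Y\) birational to \(X\) \cite[Lemma-Definition~3.1]{PS}, and \(\chi(Y,\Oc_Y)=\chi(X,\Oc_X)\).
If \(G\) has exponent \(e\), we deduce from (\ref{th:main}) and (\ref{p:Todd}) that
\begin{equation}
\label{eq:birat}
|G|\ \text{ divides }\ e^n\,\tau_n\,\chi(X,\Oc_X).
\end{equation}
When \(X\) is rationally connected, we have \(\chi(X,\Oc_X)=1\).
\end{para}

\begin{theorem}
\label{th:Burnside}
Let \(a,n\ge1\), and set \(c=\lfloor n/(p-1)\rfloor\).
If a finite group of birational automorphisms of a rationally connected complex variety of dimension \(n\) has exponent dividing \(p^a\), then its order divides \(p^{an+c}\).
The group \(\Cr_n(\Cc)\) has a subgroup of exponent \(p^a\) and order \(p^{an+c}\).
\end{theorem}
\begin{proof}
The first statement follows from \eqref{eq:birat}.

Let \(H\subset\PGL_p(\Cc)\) be generated by the diagonal matrices with entries in \(\mu_{p^a}\) and a cyclic permutation of the \(p\) coordinates.
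Then \(|H|=p^{a(p-1)+1}\).
A nondiagonal element of \(H\) is represented by a monomial matrix whose underlying permutation is a \(p\)-cycle, and the \(p\)-th power of such a matrix is scalar.
Thus \(H\) has exponent \(p^a\).
Write \(n=c(p-1)+r\).
The group \(H^c\times(\mu_{p^a})^r\) has exponent \(p^a\) and order \(p^{an+c}\), and it acts faithfully on the rational variety \((\Pp^{p-1})^c\times\Pp^r\).
\end{proof}

\section{\texorpdfstring{\(p\)}{p}-adic valuation of Lefschetz terms}
\label{sect:p-adic}

\subsection*{Strata}
In this subsection \(k\) is algebraically closed.
We give the weight \(i\) to the classes \(\gamma_i(E)\) of (\ref{p:operations}).

\begin{lemma}
\label{lemm:filtration}
Let \(H\) be a cyclic group acting on a smooth projective variety \(W\) of pure dimension \(d\), and let \(\theta\) be a faithful character of \(H\) of degree one.
Let \(y\in K_H(W)\) be an integral polynomial in classes of the form \(\gamma_l(E)\), homogeneous of weight \(i>d\).
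Then for every \(w\in K_H(W)\), the character \(\chi(W,wy)\) is divisible by \((1-\theta)^{i-d}\) in the representation ring \(R(H)\).
\end{lemma}
\begin{proof}
Let \(U\) be the complement of the origin in the representation \(\theta^{\oplus(i-d)}\).
The group \(H\) acts freely on \(U\), and the localization sequence gives
\[
K_0(U/H)=K_H(U)=R(H)/(1-\theta)^{i-d}.
\]
The smooth quasiprojective variety \(Z=(W\times U)/H\) has dimension \(i\).
The image of \(wy\) in \(K_0(Z)\) belongs to the \(i\)-th step of the \(\gamma\)-filtration, hence to the \(i\)-th step of the filtration by codimension of support \cite[V, \S3]{FL}.
It is thus a combination of classes of points.
So is its pushforward to \(U/H\), which is the image of \(\chi(W,wy)\) by flat base change.
Now each point of \(U/H\) lies on a closed curve isomorphic to \(\Gm\), the image of a line through the origin.
Its class in \(K_0(U/H)\) is therefore zero.
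\end{proof}

\begin{para}
\label{p:strata}
Let \(\langle g\rangle\) be a cyclic \(p\)-group acting, not necessarily faithfully, on a smooth projective variety \(X\) of dimension \(\le n\).
Let \(j\ge0\) and \(h=g^{p^j}\).
A \emph{stratum of level \(j\)} is the union \(W\) of all components of \(X^h\) having a given dimension \(d\), and along which the normal representation of \(\langle h\rangle\) has a given isomorphism class.
This class is the \emph{type} of \(W\).
Strata are stable under \(g\), and each component of \(X^g\) lies in exactly one stratum of level \(j\).
For \(u\in K_{\langle g\rangle}(X)\) we set
\[
\Lambda(W,u)=\sum_{F\subset W}\Lambda_F(g,u),
\]
where \(F\) runs over the components of \(X^g\) contained in \(W\).

Let \(N\) be the normal bundle of \(W\).
Since \(h\) acts trivially on \(W\), we have isotypic decompositions \(N^\vee=\bigoplus N^\vee_\eta\) and \(u|_W=\sum u_\eta\), indexed by the characters \(\eta\) of \(\langle h\rangle\).
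\end{para}

\begin{lemma}
\label{lemm:expansion}
In the situation of (\ref{p:strata}), let \(o\ge1\) be such that all eigenvalues of \(h\) on \(N\) have order \(\ge p^o\).
\begin{enumerate}[label=(\roman*), ref=\roman*]
\item\label{exp:1}
We have \(v(\Lambda(W,u))\ge-n/\varphi(p^{j+o})\).
\item\label{exp:2}
Assume that \(o\ge n+2\), and that \(p\) divides \(\chi(W,u_\eta y)(1)\) for every \(\eta\) and every integral polynomial \(y\) in the exterior powers of the bundles \(N^\vee_{\eta'}\).
Then \(v(\Lambda(W,u))>0\).
\end{enumerate}
\end{lemma}
\begin{proof}
Set \(\alpha=1/\varphi(p^j)\) and \(\beta=1/\varphi(p^{j+o})\), so that \(\alpha\ge p^{o-1}\beta\), and \(\alpha>\beta\) if \(j>0\).
Let \(H=\langle g\rangle/\langle h\rangle\), a cyclic group of order dividing \(p^j\).
Extend each \(\eta\) to a character \(\theta_\eta\) of \(\langle g\rangle\), and let \(z_\eta=\theta_\eta(g)\).
Write
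\[
N^\vee_\eta=\theta_\eta\otimes E_\eta,\qquad u_\eta=\theta_\eta\cdot w_\eta,
\]
where \(E_\eta\) is an \(H\)-equivariant bundle, of rank \(r_\eta\), and \(w_\eta\in K_H(W)\).
The sum \(r\) of the \(r_\eta\) satisfies \(r+d\le n\).
The products below run over the characters \(\eta\) such that \(r_\eta>0\).
For those, \(z_\eta\) has order \(\ge p^{j+o}\), and so \(v(1-z_\eta)\le\beta\).

Put \(t_\eta=z_\eta/(z_\eta-1)\).
From the identity \(1-z_\eta x=(1-z_\eta)(1+t_\eta(x-1))\) we obtain, on each component \(F\) of \(W^g\),
\begin{equation}
\label{eq:Euler}
\ch_g(\lambda_{-1}N^\vee)=\prod_\eta\Big((1-z_\eta)^{r_\eta}\sum_{i\ge0}t_\eta^i\ch_g(\gamma_i(E_\eta))\Big).
\end{equation}
Let \(\sum_i s_i(E)t^i\) be the inverse of the formal series \(\sum_i\gamma_i(E)t^i\).
Then \(s_i(E)\) is an integral polynomial in the \(\gamma_l(E)\), homogeneous of weight \(i\).

We claim that the series \(\sum_it_\eta^i\ch_g(s_i(E_\eta))\) converges \(p\)-adically.
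By the splitting principle, we may compute in the finite-dimensional algebra generated by the Chern roots of the eigenbundles of \(E_\eta|_F\), over a finite extension of \(\Qq_p\).
There the series is a product of geometric series of ratio \(-t_\eta(z\exp(\xi)-1)\), where \(z^{p^j}=1\) and \(\xi\) is nilpotent.
Either \(z=1\), or \(j>0\) and \(v(z-1)\ge\alpha>\beta\).
So the ratio is the sum of a scalar of positive valuation and a nilpotent element, which proves the claim.

We may thus invert \eqref{eq:Euler} termwise.
The bundle \(N_F\) is the sum of \(N|_F\) and of the normal bundle of \(F\) in \(W\).
Applying \eqref{eq:Lefschetz} on \(W\), we find that \(\Lambda(W,u)\) is a convergent sum of terms
\begin{equation}
\label{eq:term}
z_{\eta_0}\prod_\eta\frac{t_\eta^{i_\eta}}{(1-z_\eta)^{r_\eta}}\cdot\rho(g),
\qquad\text{where }\ \rho=\chi\Big(W,\,w_{\eta_0}\prod_\eta s_{i_\eta}(E_\eta)\Big)\in R(H),
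\end{equation}
indexed by a character \(\eta_0\) and integers \(i_\eta\ge0\).
Let \(i=\sum i_\eta\).
The factor in front of \(\rho(g)\) has valuation at least \(-(r+i)\beta\ge-(n+i-d)\beta\).
By (\ref{lemm:filtration}) we have \(v(\rho(g))\ge\max(0,i-d)\alpha\).
As \(\alpha\ge\beta\), the term \eqref{eq:term} has valuation at least \(-n\beta\).
This proves \eqref{exp:1}.

Twisting by characters does not change Euler characteristics.
So under the assumptions of \eqref{exp:2}, the integer \(\rho(1)\) is divisible by \(p\).
Since \(v(\rho(g)-\rho(1))\ge\alpha\) and \(\alpha\le1\), we now have \(v(\rho(g))\ge\max(1,i-d)\alpha\).
The term \eqref{eq:term} then has valuation at least
\[
\max(1,i-d)\big(\alpha-(n+1)\beta\big),
\]
and \(\alpha\ge p^{n+1}\beta>(n+1)\beta\).
\end{proof}

\subsection*{Localization}
The field \(k\) is again arbitrary.
When a group \(C\) acts on a smooth projective \(k\)-variety \(X\), we denote by \(\eu_C(X)\) the gcd of the Euler characteristics of the classes in \(K_C(X)\).
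If \(W\subset X\) is a smooth \(C\)-stable closed subvariety, pushing forward shows that \(\eu_C(X)\) divides \(\eu_C(W)\).
The next statement is an analogue, for cyclic groups of large order, of the localization theorem for torus actions.

\begin{proposition}
\label{prop:localization}
Let \(C\) be a \(p\)-group acting on a smooth projective \(k\)-variety \(X\) of dimension \(\le n\).
Let \(g\) be a central element of \(C\) such that all characters of \(\langle g\rangle\) take their values in \(k\), and let \(g'=g^{p^{n(n+1)}}\).
If \(\eu_C(X)\) is prime to \(p\), then so is \(\eu_C(X^{g'})\).
\end{proposition}
\begin{proof}
Let \(J=\{0,n+1,2(n+1),\dots,n(n+1)\}\).
Given a component \(F\) of \(X^g_{\kb}\), call \(j\in J\) a \emph{gap} for \(F\) if no eigenvalue of \(g\) on \(N_F\) has order \(p^l\) with \(j<l\le j+n+1\).
There are \(n+1\) such intervals, which are disjoint, and at most \(n\) eigenvalues.
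So \(F\) has a gap.
Let \(j(F)\) be the largest one, and \(W(F)\) the stratum of level \(j(F)\) containing \(F\).

The type of a stratum \(W\) of level \(j\) determines the orders exceeding \(p^j\) of the eigenvalues of \(g\) on \(N_F\), for any \(F\subset W\): these are the orders of the eigenvalues of \(g^{p^j}\) on the normal bundle of \(W\), multiplied by \(p^j\).
Hence it determines the gaps \(\ge j\) of \(F\).
Consequently \(F'\subset W(F)\) implies that \(j(F')=j(F)\) and \(W(F')=W(F)\).
The strata \(W(F)\) thus partition the set of components of \(X^g_{\kb}\), and for \(u\in K_C(X)\) the formula \eqref{eq:Lefschetz} becomes
\[
\chi(X,u)(g)=\sum_W\Lambda(W,u),
\]
where \(W\) runs over these strata.

Suppose that \(p\) divides \(\eu_C(X^{g'})\).
Let \(W\) be one of the strata in this sum, and \(j\) its level.
Since \(j\) is a gap, the eigenvalues of \(g^{p^j}\) on the normal bundle of \(W\) have order \(\ge p^{n+2}\).
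By the assumptions on \(g\), the variety \(W\) is defined over \(k\) and \(C\)-stable, and the classes \(u_\eta\) and \(N^\vee_\eta\) come from \(K_C(W)\).
As \(W\subset X^{g'}\), the prime \(p\) divides \(\eu_C(W)\).
So \(v(\Lambda(W,u))>0\) by (\ref{lemm:expansion}.\ref{exp:2}).
It follows that \(\chi(X,u)(g)\) has positive valuation.
The order of \(g\) being a power of \(p\), the same is true of \(\chi(X,u)(1)\).
Thus \(p\) divides \(\eu_C(X)\).
\end{proof}

\section{Orders of elements}
\label{sect:orders}

\begin{para}
\label{p:setting}
In this section and the next, we assume that \(k\) contains exactly \(p^m\) roots of unity of \(p\)-power order, with \(2<p^m<\infty\).
We let \(X\) be a smooth, projective, geometrically connected \(k\)-variety of dimension \(n\ge1\) such that \(\chi(X,\Oc_X)\) is prime to \(p\), and \(G\) a \(p\)-group acting faithfully on \(X\).
We set
\[
c=\lfloor n/(p-1)\rfloor,\qquad \ell=\lceil\log_pn\rceil,\qquad\delta=2\ell+1.
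\]
By (\ref{p:Todd}), the variety \(X\) has a Chern number of valuation \(c\).
\end{para}

\begin{proposition}
\label{prop:exponent}
The exponent of \(G\) divides \(p^{m+\delta}\).
\end{proposition}
\begin{proof}
Let \(g\in G\) have order \(p^a\), where we may assume that \(a>m+\ell+1\).
Let \(h=g^{p^\ell}\).
The strata of level \(\ell\) in \(X_{\kb}\) are determined by their types.
Write \(\Lambda_\tau=\Lambda(W,\Oc_X)\) when \(W\) is a nonempty stratum of type \(\tau\).
The sum of the \(\Lambda_\tau\) is \(\chi(X,\Oc_X)(g)\), which has valuation zero because \(\chi(X,\Oc_X)(1)\) does.
As \(\varphi(p^{\ell+1})\ge n\), we have \(v(\Lambda_\tau)\ge-1\) by (\ref{lemm:expansion}.\ref{exp:1}).

Let \(\Omega_b=\Qq_p(\mu_{p^b})\).
By our assumption on \(k\), the image of the cyclotomic character \(\Aut(\kb/k)\to\Zz_p^\times\) is \(1+p^m\Zz_p\).
We identify this group with the Galois group of \(\bigcup_b\Omega_b\) over \(\Omega_m\).
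An element \(\sigma\) of \(\Aut(\kb/k)\) permutes the components of \(X^g_{\kb}\), carries \(z\)-eigenbundles to \(\sigma(z)\)-eigenbundles, and preserves intersection numbers.
So \(1+p^m\Zz_p\) permutes the types, and \(\Lambda_{\sigma\tau}=\sigma(\Lambda_\tau)\).

The stabilizer of a type \(\tau\) is \(1+p^b\Zz_p\), for some \(b\ge m\).
Then \(\Lambda_\tau\in\Omega_b\), and the orbit of \(\tau\) contributes \(\Tr_{\Omega_b/\Omega_m}(\Lambda_\tau)\) to the sum.
The ring of integers of \(\Omega_b\) is spanned by \(\mu_{p^b}\), and the trace of each element of \(\mu_{p^b}\) is divisible by \(p^{b-m}\).
This contribution therefore has valuation at least \(b-m-1\).
Hence \(b\le m+1\) for some type \(\tau\).

By (\ref{p:tangent}) this \(\tau\) is a faithful representation of the cyclic group \(\langle h\rangle\), so it contains a character of order \(p^{a-\ell}\).
It then contains the \(p^{a-\ell-m-1}\) conjugates of that character under \(1+p^{m+1}\Zz_p\).
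Thus \(p^{a-\ell-m-1}\le n\le p^\ell\).
\end{proof}

\begin{corollary}
\label{cor:all_m}
We have \(v_p(|G|)\le(m+\delta)n+c\).
\end{corollary}
\begin{proof}
Combine (\ref{prop:exponent}) with (\ref{th:main}).
\end{proof}

\begin{remark}
Using (\ref{p:regularization}) and the field \(\Qq(\sqrt{-1})\), we find that a finite \(2\)-subgroup \(G\) of \(\Cr_n(\Qq)\) satisfies \(v_2(|G|)\le(2\lceil\log_2n\rceil+4)n\).
On the other hand \(\PGL_2(\Qq)\) contains a dihedral group of order \(8\).
Its wreath product with a \(2\)-Sylow subgroup of \(S_n\) acts on \((\Pp^1)^n\), and has order \(2^{3n+v_2(n!)}\).
\end{remark}

\section{Optimal Minkowski bounds}
\label{sect:Minkowski}

We begin with two standard facts from group theory.

\begin{lemma}
\label{lemm:Aut}
Let \(A\) be a finite abelian \(p\)-group of rank \(\le r\), and \(\Gamma\) a subgroup of \(\Aut(A)\) of exponent dividing \(p^t\).
Then \(|\Gamma|\le p^{(t+2)r^2}\).
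\end{lemma}
\begin{proof}
The additive group of the ring \(R=\End(A)\) has rank \(\le r^2\).
So \(\Gamma\cap(1+p^2R)\) has index \(\le p^{2r^2}\) in \(\Gamma\).
For \(y\in p^2R\), the binomial formula shows that \((1+y)^{p^t}-1\) is the product of \(p^ty\) with an element of \(1+pR\), which is a unit.
Thus \(p^ty=0\) when \(1+y\in\Gamma\), and at most \(p^{tr^2}\) elements of \(R\) are killed by \(p^t\).
\end{proof}

\begin{lemma}
\label{lemm:lift}
Let \(\Gamma\) be a group of order dividing \(p^b\), and \(\rho\colon\Gamma\to\GL_n(\Zz/p^S)\) a morphism, where \(S>2b\).
Then the image of \(\Gamma\) in \(\GL_n(\Zz/p^{S-b})\) has order at most \(p^{M(n,p)}\).
\end{lemma}
\begin{proof}
Choose lifts \(r(x)\in\GL_n(\Zz_p)\) of the matrices \(\rho(x)\), and write
\[
r(x)r(y)=\big(1+p^Sz(x,y)\big)r(xy).
\]
Modulo \(p^{S-b}\), the function \(z\) is a \(2\)-cocycle for the conjugation action of \(\Gamma\) on matrices.
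Hence \(p^bz\) is the coboundary of some cochain \(f\), modulo \(p^{S-b}\).
The map \(x\mapsto(1-p^{S-b}f(x))r(x)\) is then multiplicative modulo \(p^{2(S-b)}\), and \(2(S-b)>S\).
Iterating, we obtain a morphism \(\Gamma\to\GL_n(\Zz_p)\) congruent to \(\rho\) modulo \(p^{S-b}\).

Its character takes values in \(\Qq_p\cap\Qq(\mu_{p^b})=\Qq\).
By Schur's theorem (see \cite[\S2]{Ser07}), a finite linear \(p\)-group of degree \(n\) in characteristic zero with rational traces has order at most \(p^{M(n,p)}\).
\end{proof}

\begin{theorem}
\label{th:Minkowski}
In the situation of (\ref{p:setting}), assume that \(m>41n^3\) or \(p>n+1\).
Then
\[
v_p(|G|)\le mn+M(n,p).
\]
\end{theorem}
\begin{proof}
Since \(X\) has a Chern number not divisible by \(p^{c+1}\), the group \(G\) embeds in \(\GL_{p^cn}(k)\) by \cite[Theorem~4]{Hau}.
If \(p>n+1\), then \(c=0\), and \(v_p(|G|)\le mn\) by the Minkowski--Schur bound (see \cite[\S5]{Hau}).
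From now on we assume that \(m>41n^3\), and that \(v_p(|G|)\ge mn\).
Set
\[
b=(c+\ell+2)(n+c)^2,\qquad S=m-b-2c-n\delta.
\]
From \(c\le n\) and \(\ell\le n-1\), we get \(b\le12n^3\) and \(2c+n\delta+n(n+1)\le5n^3\).
Therefore
\begin{equation}
\label{eq:S}
S>2b+n(n+1).
\end{equation}

\emph{A large homocyclic subgroup.}
Over \(\kb\), representations of \(p\)-groups are monomial.
So \(G\) has an abelian normal subgroup such that the quotient permutes faithfully a set of \(p^cn\le p^{c+\ell}\) elements.
Let \(A\) be a maximal abelian normal subgroup containing it.
Then \(G/A\) has exponent dividing \(p^{c+\ell}\), and it acts faithfully on \(A\) because \(G\) is a \(p\)-group.

Write \(A\simeq\prod_{i\ge1}\Zz/p^{a_i}\) with \(a_1\ge a_2\ge\dots\ge0\).
Applying (\ref{th:main}) to the \(p^s\)-torsion subgroup of \(A\) yields
\[
\sum_i\min(a_i,s)\le sn+c\qquad\text{for all }s\ge0.
\]
Taking \(s=1\), we see that \(A\) has rank \(\le n+c\), and so \(|G/A|\le p^b\) by (\ref{lemm:Aut}).
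Taking \(s=a_{n+1}\), we see that \(\sum_{i>n}a_i\le c\).
Thus \(a_1+\dots+a_n\ge mn-b-c\).
Since \(a_1\le m+\delta\) by (\ref{prop:exponent}), this implies that \(a_n-c\ge S\).

For \(s\le S\), let \(A_s\) be the \(p^s\)-torsion subgroup of the group of \(p^c\)-th powers in \(A\).
By the above \(A_s\simeq(\Zz/p^s)^n\), and \(A_s\) is normal in \(G\).
The action of \(G/A\) on \(A_s\) is the reduction modulo \(p^s\) of its action on \(A_S\).
Let \(C\) be the centralizer of \(A_{S-b}\) in \(G\).
By \eqref{eq:S} and (\ref{lemm:lift}), we have
\[
|G/C|\le p^{M(n,p)}.
\]
It remains to prove that \(|C|\le p^{mn}\).\\

\emph{A fixed point of the centralizer.}
The integer \(\eu_C(X)\) divides \(\chi(X,\Oc_X)\), hence is prime to \(p\).
The elements of \(A_{S-b}\) are central in \(C\), and their orders divide \(p^m\).
We apply (\ref{prop:localization}) to \(n\) generators of \(A_{S-b}\) in turn, each time replacing the variety with the fixed locus just obtained.
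This shows that \(\eu_C(W)\) is prime to \(p\), where \(W\) is the fixed locus of \(A_{S-b-n(n+1)}\).
By \eqref{eq:S} the latter group contains \(A_1\simeq(\Zz/p)^n\).

At any geometric point of \(W\), the group \(A_1\) acts faithfully on the tangent space of \(X\), by (\ref{p:tangent}).
It must do so through \(n\) independent characters.
None of them is trivial, so \(W\) is finite \'etale over \(k\).
The Euler characteristic of an equivariant bundle on a \(C\)-orbit of closed points of \(W\) is a multiple of the total degree of that orbit.
Hence some orbit has degree prime to \(p\).
As \(C\) is a \(p\)-group, this orbit consists of a single point \(x\), and \(C\) acts trivially on its residue field \(\kappa\).

By (\ref{p:tangent}) the group \(C\) acts faithfully on the \(\kappa\)-vector space \(T_{X,x}\).
It preserves each of the \(n\) eigenlines of its central subgroup \(A_1\), and thus embeds in \((\kappa^\times)^n\).
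Now \([\kappa:k]\) is prime to \(p\), while a root of unity of order \(p^{m+1}\) has degree \(p\) over \(k\).
So \(C\) embeds in \((\mu_{p^m})^n\).
\end{proof}

\begin{corollary}
Let \(k\) be a field of characteristic zero as in (\ref{p:setting}), and assume that \(m>41n^3\) or \(p>n+1\).
Then the largest order of a finite \(p\)-subgroup of \(\Cr_n(k)\) is \(p^{mn+M(n,p)}\).
\end{corollary}
\begin{proof}
The upper bound follows from (\ref{p:regularization}) and (\ref{th:Minkowski}).
By Minkowski's theorem (see \cite[\S1]{Ser07}), the group \(\GL_n(\Zz)\) has a subgroup \(\Gamma\) of order \(p^{M(n,p)}\).
The group \((\mu_{p^m})^n\rtimes\Gamma\) acts faithfully on the rational \(k\)-variety \(\Gm^n\).
\end{proof}

\begin{remark}
\label{rem:Fermat}
Some condition on \(m\) is needed in (\ref{th:Minkowski}), although ours is presumably far too strong.
Let \(q=p^m>2\), and let \(X\subset\Pp^q\) be the Fermat hypersurface of degree \(q\) over \(\Qq(\mu_q)\).
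It is a Fano variety of dimension \(n=q-1\), and here \(c=(q-1)/(p-1)=v_p(q!)\).
Diagonal and permutation matrices provide a \(p\)-group of automorphisms of \(X\) of order \(p^{mq+c}\).
Since \(M(n,p)=c+v_p(c!)\), we have
\[
(mq+c)-(mn+M(n,p))=m-v_p(c!),
\]
which equals \(1\) when \(m=1\) or \(m=2\).
For \(q=3\) this is the exceptional case in Serre's bound for \(\Cr_2(k)\) \cite{Ser09}.
\end{remark}

\begin{thebibliography}{BFQ79}

\bibitem[AS68]{AS}
M.~F. Atiyah and I.~M. Singer.
\newblock The index of elliptic operators. III.
\newblock {\em Ann. of Math. (2)}, 87:546--604, 1968.

\bibitem[BFQ79]{BFQ}
P.~Baum, W.~Fulton, and G.~Quart.
\newblock Lefschetz--Riemann--Roch and coherent sheaves on singular varieties.
\newblock {\em Acta Math.}, 143:193--211, 1979.

\bibitem[Bir21]{Bir}
C.~Birkar.
\newblock Singularities of linear systems and boundedness of Fano varieties.
\newblock {\em Ann. of Math. (2)}, 193(2):347--405, 2021.

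\bibitem[Don69]{Don}
P.~Donovan.
\newblock The Lefschetz--Riemann--Roch formula.
\newblock {\em Bull. Soc. Math. France}, 97:257--273, 1969.

\bibitem[FL85]{FL}
W.~Fulton and S.~Lang.
\newblock {\em Riemann--Roch algebra}.
\newblock Grundlehren Math. Wiss. 277. Springer, 1985.

\bibitem[Hau26]{Hau}
O.~Haution.
\newblock Essential \(p\)-dimension and Chern numbers.
\newblock {\em Preprint}, 2026. \texttt{arXiv:2608.08877}.

\bibitem[Hir66]{Hir}
F.~Hirzebruch.
\newblock {\em Topological methods in algebraic geometry}.
\newblock Third edition. Springer, 1966.

\bibitem[HP76]{HP}
M.~Herzog and C.~E. Praeger.
\newblock On the order of linear groups of fixed finite exponent.
\newblock {\em J. Algebra}, 43:216--220, 1976.

\bibitem[Kul87]{Kul}
R.~S. Kulkarni.
\newblock Symmetries of surfaces.
\newblock {\em Topology}, 26(2):195--203, 1987.

\bibitem[KZ26]{KZ}
J.~Koll\'ar and Z.~Zhuang.
\newblock Essential dimension of isogenies.
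\newblock {\em Pure Appl. Math. Q.}, 22(2):675--690, 2026.

\bibitem[Ols78]{Ols}
A.~Yu. Ol'shanskii.
\newblock The number of generators and orders of abelian subgroups of finite \(p\)-groups.
\newblock {\em Math. Notes}, 23:183--185, 1978.

\bibitem[PS14]{PS}
Yu. Prokhorov and C.~Shramov.
\newblock Jordan property for groups of birational selfmaps.
\newblock {\em Compos. Math.}, 150(12):2054--2072, 2014.

\bibitem[Ser07]{Ser07}
J.-P. Serre.
\newblock Bounds for the orders of the finite subgroups of \(G(k)\).
\newblock In {\em Group representation theory}, pages 405--450. EPFL Press, 2007.

\bibitem[Ser09]{Ser09}
J.-P. Serre.
\newblock A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank 2 over an arbitrary field.
\newblock {\em Mosc. Math. J.}, 9(1):183--198, 2009.

\bibitem[Tho87]{Tho}
R.~W. Thomason.
\newblock Algebraic \(K\)-theory of group scheme actions.
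\newblock In {\em Algebraic topology and algebraic \(K\)-theory}, Ann. of Math. Stud. 113, pages 539--563. Princeton Univ. Press, 1987.

\bibitem[Xu20]{Xu}
J.~Xu.
\newblock A remark on the rank of finite \(p\)-groups of birational automorphisms.
\newblock {\em C. R. Math.}, 358(7):827--829, 2020.

\bibitem[Zai26]{Zai}
A.~Zaitsev.
\newblock Finite subgroups of Cremona group of rank \(3\) over the field of rational numbers.
\newblock {\em Preprint}, 2026. \texttt{arXiv:2602.06162}.

\end{thebibliography}
\end{document}
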